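# Lucas sequences whose $n$th term is an almost perfect power: effective bounds

Claude

*Autonomous unpublished manuscript*

**Abstract**

Fix integers $k\ne0$ and $r\ge2$, and let $U_n(P,Q)$ be the Lucas sequence with coprime parameters $P,Q$. For every sufficiently large composite $n_0$, we bound effectively all non-degenerate solutions of $U_n(P,Q)=ky^r$ with $n_0\mid n$, where $n,P,Q,y$ are all unknown. The discriminant may have either sign, and nothing is assumed about class numbers or Mordell–Weil ranks. For sequences with rational roots, $n_0$ may also be prime. In particular, the rational points of $y^2=\Phi_p(x)$ can be effectively determined for every large prime $p$.

## 1 Introduction

For non-zero coprime integers $P,Q$, put $U_0=0$, $U_1=1$ and $U_n=PU_{n-1}-QU_{n-2}$. Our subject is the equation

$$U_n(P,Q)=ky^r,\qquad k\neq0,\quad r\ge2. \tag{1}$$

For a given sequence it is effectively solvable, by Pethő [21] and Shorey and Stewart [24]. Bugeaud, Mignotte and Siksek [8] found all the perfect powers in the Fibonacci sequence.

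Much less is known when $P$ and $Q$ both vary. Ribenboim and McDaniel [22] treat squares when $PQ$ is odd and $P^2-4Q>0$. Bremner and Tzanakis [5], [6] find all squares with $8\le n\le12$. Ivorra [17] finds the rational points of $y^2=\Phi_p(x)$ and $py^2=\Phi_p(x)$ for $p=11,13,17$; these curves correspond to sequences with rational roots.

In [7], Bremner and Tzanakis prove that for $r=2$ and fixed $k$ and $n\ge8$, only finitely many pairs $(P,Q)$ occur. Darmon and Granville [12] give the analogue for higher powers. Both results rest on Faltings' theorem and give no way of finding the pairs. As is pointed out in [7], this is the ineffective step in their programme for (1). We make it effective for every exponent and all large composite indices.

| $(P,Q)$ | $n$ | $r$ | Result | References |
|---|---|---|---|---|
| given | unknown | unknown | effective | [21], [24] |
| unknown | $8\le n\le12$ | $2$ | solved for $k=1$ | [5], [6] |
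| unknown | given, large | given | finite, ineffective | [7], [12] |
| unknown | any multiple of a large composite $n_0$ | given | effective | Theorem 2.1 |
| unknown, rational roots | any multiple of a large $n_0$ | given | effective | Theorem 2.2 |

These are cases of the effective Mordell problem. The criteria of Dem'janenko–Manin and of Garcia-Fritz and Pasten (see [14]) require a small Mordell–Weil rank, and that of Alpöge [1] requires a map to a Hilbert modular variety. We proceed differently. A solution of (1) produces an infinite tower of covers of the line in which two rational points split completely, and such a tower forces the solution to be small.

Several ideas are borrowed. The use of covers with prescribed ramification comes from [12]. Keller and Pagano [18] and Chenal [11] have recently built towers over arithmetic surfaces from the Golod–Shafarevich inequality. Cutting a tower by deep relations appears in Hajir, Maire and Ramakrishna [16]. Our height bound is in the spirit of the Lefschetz theorems of Nori [20], Bost [3], and Bost and Charles [4]. The use of annihilators of cyclotomic class groups follows Mihăilescu [19]. Since these class groups may be large, we use the Rubin–Stark theorem over $\mathbb Q$ to show that whatever they add to the descent is lost from the cyclotomic units.

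We do not prove the expected absolute bound for $n$ in (1). Prime indices with irrational roots remain open, and our bounds are far too large for computation.

Section 2 states the results, together with a general criterion, Theorem 2.4. Section 3 verifies the criterion for Lucas sequences, and Section 4 gives two examples. Sections 5 and 6 prove the criterion.

## 2 Preliminaries and main results

Let $\alpha,\beta$ be the roots of $x^2-Px+Q$, and put $V_n=\alpha^n+\beta^n$. We always assume that $n\ge1$ and

$$PQ\ne0,\qquad \gcd(P,Q)=1,\qquad \alpha/\beta\ \text{ is not a root of unity}. \tag{2}$$

**Theorem 2.1.** *Let $k\ne0$ and $r\ge2$. There is an effectively computable $n_1(k,r)$ with the following property. If $n_0>n_1$ is composite, then all solutions of (1), (2) with $n_0\mid n$ satisfy $\max(n,|P|,|Q|)\le C$, where $C=C(n_0,k,r)$ is effectively computable.*

**Theorem 2.2.** *For the solutions in which $P^2-4Q$ is a square, the same holds for prime $n_0>n_1$.*

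Taking $r=2$ and $k=1$ gives the statement about $y^2=\Phi_p(x)$ in the abstract. Problem 1 of [7] concerns indices with prescribed prime factors, and for these we have the following.

**Corollary 2.3.** *Given $k$, $r$ and a finite set $\mathcal S$ of primes, there is an effective bound for $n$ in all solutions of (1), (2) whose index is composed of primes in $\mathcal S$.*

*Proof.* For each $p\in\mathcal S$, apply Theorem 2.1 to one power $p^a>n_1$ with $a\ge2$. An index divisible by none of these powers is smaller than their product. $\square$

We now state the criterion. Let $\ell$ be a prime and $K$ a number field containing the $\ell$th roots of unity. Let $a_1,\dots,a_m$ be distinct non-zero integers of $K$, with $m\ge7$. Let $S$ be a finite set of places containing the infinite places and those dividing $\ell\prod_{i\ne j}(a_i-a_j)$. Write $K(S,\ell)$ for the group of classes in $K^*/K^{*\ell}$ whose order at every prime outside $S$ is divisible by $\ell$. Its dimension over $\mathbb F_\ell$ is

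$$s=|S|+\dim \mathrm{Cl}_S(K)[\ell].$$

**Theorem 2.4.** *Let $X,Z$ be non-zero coprime rational integers such that each $X-a_iZ$ is non-zero and lies in $K(S,\ell)$. Let $t$ be the dimension of the subspace spanned by all the $X-a_iZ$ and all the $a_i-a_j$ with $i\ne j$. If*

$$t+\frac{s}{m-3}<m-3, \tag{3}$$

*then $\max(|X|,|Z|)$ is bounded effectively in terms of $K,S,\ell$ and the $a_i$.*

*Proof.* See Sections 5 and 6. $\square$

To apply this, fix a prime $\ell\mid r$. Suppose that $n=Nj$ in (1). Then $U_n=U_j\cdot U_N(V_j,Q^j)$. The greatest common divisor of the two factors divides $N$ (see [7, §2]), and $\gcd(V_j,Q)=1$. Hence

$$\ell\mid \operatorname{ord}_{p_0}U_N(V_j,Q^j)\quad\text{for every prime } p_0\nmid kN. \tag{4}$$

It suffices to bound $|V_j|$ and $|Q|^j$ for one divisor $N$ of $n_0$. Indeed, this bounds $j\,h(\alpha/\beta)$, where $h$ is the absolute logarithmic height. Since $\alpha/\beta$ has degree at most 2 and is not a root of unity, both $j$ and $h(\alpha/\beta)$ are then bounded. So is the height of $P^2/Q=\alpha/\beta+2+\beta/\alpha$.

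## 3 Terms of Lucas sequences that are almost powers

Write $L_d=\mathbb Q(\zeta_d)$, and $E_d$ for its maximal real subfield. For a number field $K$, let $\widetilde K$ be the $\mathbb F_\ell$-space obtained from $K^*$ by factoring out roots of unity and $\ell$th powers. Implied constants in this section are effective and depend only on $k$ and $\ell$.

### 3.1 Two lemmas on cyclotomic units

**Lemma 3.1.** *Let $d>2$ be a prime power or a product of two odd primes. Let $w\in E_d^*$ have order divisible by $\ell$ at every prime not dividing $d$. Then the conjugates of $w$ and of $1-\zeta_d$ together span a subspace of $\widetilde L_d$ of dimension at most $\varphi(d)/2+8$.*

The trivial bound is $\varphi(d)$. When $\ell\nmid\varphi(d)$, the lemma is essentially Thaine's theorem [25, §15.2].

*Proof.* Put $G=\operatorname{Gal}(E_d/\mathbb Q)$. Every ideal class contains infinitely many primes of degree one. After multiplying $w$ by an $\ell$th power, we may therefore assume that $(w)=\mathfrak q^\ell$ away from $d$, where $\mathfrak q$ lies above a completely split prime $q_0\nmid d$.

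Let $\Sigma$ consist of $\infty$, $q_0$ and the primes dividing $d$. Let $M_0$ be the group of $\Sigma$-units of $E_d$ modulo $\pm1$. Let $M$ be the group generated by $M_0$ and $u=1-\zeta_d$ modulo roots of unity, written additively. Both $2u$ and $(\sigma-1)u$, for $\sigma\in G$, lie in $M_0$. So $M$ is a $\mathbb Z[G]$-lattice and $[M:M_0]\le2$.

We use Rubin's Conjecture B′ [23], which is a theorem for abelian extensions of $\mathbb Q$ (Burns [9], building on Burns–Greither and Flach; see also [10, §1]). The case we need is the following. Let $T=\{q_1\}$, with $q_1\notin\Sigma$ an odd prime, and let $\mathcal O^*_{\Sigma,T}$ be the group of $\Sigma$-units congruent to 1 modulo $q_1$. Let $\Theta''$ be the coefficient of the quadratic term at 0 of the $\Sigma$-truncated, $T$-modified equivariant $L$-function. Let $\varepsilon\in\mathbb R\otimes\bigwedge^2_{\mathbb Z[G]}\mathcal O^*_{\Sigma,T}$ be the element, supported on the same characters as $\Theta''$, whose regulator at the split places $\infty,q_0$ is $\Theta''$. Then

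$$(\phi\wedge\psi)(\varepsilon)\in\mathbb Z[G]\qquad\text{for all }\phi,\psi\in\operatorname{Hom}_G(\mathcal O^*_{\Sigma,T},\mathbb Z[G]).$$

Here $\varepsilon$ can be written down. Put $\delta=1-q_1\sigma_{q_1}^{-1}$. The rank one Stark element for $\Sigma\setminus\{q_0\}$ is $\delta u$ (see [10, §1]). Adding $q_0$ multiplies the leading term by $\log q_0$. Since $u$ is a unit above $q_0$, the regulator of $u\wedge w$ is triangular, and its entry for $w$ at $q_0$ is $\pm\ell\log q_0$. Thus

$$\varepsilon=\pm\,\ell^{-1}\delta\,(u\wedge w).$$

By Dirichlet's theorem, as $q_1$ varies the elements $\delta$ generate an ideal containing $2$ and every $\sigma-1$. Consequently

$$(\sigma-1)\bigl(\phi(u)\psi(w)-\phi(w)\psi(u)\bigr)\in\ell\,\mathbb Z[G] \tag{5}$$

for all $\sigma\in G$ and all $\phi,\psi\in\operatorname{Hom}_G(M,\mathbb Z[G])$.

Put $R=\mathbb F_\ell[G]$ and $\overline M=M/\ell M$. The maps $\phi$ are exactly the maps $x\mapsto\sum_\sigma\phi_0(\sigma^{-1}x)\sigma$ with $\phi_0\in\operatorname{Hom}(M,\mathbb Z)$. This has two consequences.

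- The elements $\phi(u)$ form an ideal $\mathfrak I$ of $R$ with $\dim\mathfrak I=\dim Ru$.
- The maps $\psi$ separate the points of $\overline M$, so (5) gives $\phi(u)w-\phi(w)u\in\overline M^{\,G}$.

Hence $\mathfrak Iw\subseteq Ru+\overline M^{\,G}$, and

$$\dim(Ru+Rw)\le\dim Ru+\dim\overline M^{\,G}+\dim R/\mathfrak I=|G|+\dim\overline M^{\,G}.$$

It remains to bound the last term. Invariant ideals prime to $\Sigma$ come from $\mathbb Q$, so Hilbert's Theorem 90 gives $H^1(G,\mathcal O_\Sigma^*)=0$. Since $G$ is generated by two elements,

$$|H^1(G,M)|\le|H^2(G,\mathbb Z/2)|\cdot|H^1(G,\mathbb Z/2)|\le2^5.$$

Also $M^G$ has rank at most 3. Therefore $\dim\overline M^{\,G}\le8$. $\square$

**Lemma 3.2.** *Let $d$ be a power of a prime $p$, with $d$ large. Let $e,e'\le\sqrt d$ be distinct positive integers prime to $p$, with $e'=1$ if $p=\ell$. Then the conjugates of $(1-\zeta_d^{e})/(1-\zeta_d^{e'})$ span a subspace of $\widetilde L_d$ of dimension $\gg d^{1/4}$.*

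*Proof.* Put $\zeta=\zeta_d$ and $B=\lfloor d^{1/4}/(3\sqrt\ell)\rfloor$, so that $2\ell B^2\sqrt d<\varphi(d)$. Let $b$ run over the integers in $[1,B]$ prime to $p$, and put

$$g(x)=\prod_b\left(\frac{1-x^{be}}{1-x^{be'}}\right)^{c_b},\qquad 0\le c_b<\ell,$$

with the $c_b$ not all zero. Roots of unity account for at most one dimension, so it suffices to show that the unit $g(\zeta)$ is not an $\ell$th power. Suppose that it is, and let $b_0$ be the least $b$ with $c_b\ne0$.

Assume first that $p\ne\ell$. On elements prime to $\ell$, the map $y\mapsto(y^\ell/\sigma_\ell(y)-1)/\ell$ is a homomorphism to the additive group $\mathbb Z[\zeta]/\ell$. It sends $1-\zeta^b$ to $\rho(\zeta^b)$, where

$$\rho(x)=\frac{\bigl((1-x)^\ell-1+x^\ell\bigr)/\ell}{1-x^\ell}=-x+\cdots\in\mathbb F_\ell(x).$$

So $\sum_b c_b\bigl(\rho(x^{be})-\rho(x^{be'})\bigr)$ vanishes in $\mathbb F_\ell[x]/(\Phi_d)$. This rational function is non-zero, since its order at $0$ is $b_0\min(e,e')$. Its numerator has degree at most $2\ell B^2\sqrt d<\varphi(d)$, a contradiction.

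If $p=\ell$, then $g$ is a polynomial of degree less than $\varphi(d)$. It is congruent modulo $(\ell,\Phi_d)$ to a polynomial in $x^\ell$. Since $\Phi_d$ is itself a polynomial in $x^\ell$, the reduction of $g$ lies in $\mathbb F_\ell[x^\ell]$. This is impossible, because $g=1+c_{b_0}x^{b_0}+\cdots$ and $\ell\nmid b_0$. $\square$

### 3.2 Proof of Theorem 2.1

Let $p^a$ be the largest prime power dividing $n_0$. It tends to infinity with $n_0$. If $a\ge2$, put $N=p^a$. Otherwise put $N=pq$, where $q<p$ is another prime factor of $n_0$.

Given a solution with $n=Nj$, put $X=V_j^2$ and $Z=Q^j$. Let the $a_i$ be the numbers

$$\theta_\zeta=2+\zeta+\zeta^{-1},\qquad \zeta^N=1,\quad\zeta\ne\pm1.$$

There are $m=\sum_{d\mid N,\,d>2}\varphi(d)/2=\lfloor (N-1)/2\rfloor$ of them. Then $U_N(V_j,Q^j)=\prod_i(X-a_iZ)$, with an extra factor $V_j$ when $N$ is even. Since

$$\theta_\zeta-\theta_\eta=\zeta^{-1}(1-\zeta\eta)(1-\zeta\eta^{-1}), \tag{6}$$

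all these factors are pairwise coprime away from $N$. (For $V_j$, use $\theta_{-1}=0$.) By (4), each $X-a_iZ$ has order divisible by $\ell$ at all primes not dividing $kN$.

Take $K=\mathbb Q(\zeta_N,\zeta_\ell)$, and let $S$ consist of the infinite places and those dividing $k\ell N$. Then $|S|\ll N$. By Minkowski's bound, the logarithm of the class number of $K$ is $O(N\log N)$. So $s/(m-3)\ll\log N$, and (3) will hold for large $N$ once we show that

$$m-t\gg N^{1/8}. \tag{7}$$

For $d\mid N$ with $d>2$, put $w_d=X-\theta_{\zeta_d}Z$. If a prime above $p_0\nmid d$ divides $w_d$, then $\theta_{\zeta_d}$ reduces into $\mathbb F_{p_0}$, and so

$$d\mid p_0\pm1. \tag{8}$$

In particular, if $d>|k|+1$, then $w_d$ is prime to every prime factor of $k$ that does not divide $d$.

Let $\mathcal C_d$ and $\mathcal W_d$ be the spans in $\widetilde K$ of the conjugates of $1-\zeta_d$ and of $w_d$. By (6), $t$ exceeds the dimension of the sum of all these spaces by at most 1. In estimating the quotients below, we apply both lemmas in $\widetilde L_d$ and then map to $\widetilde K$.

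**Case $N=p^a$.** Every $\mathcal C_d$ lies in $\mathcal C_N$. Lemma 3.1 gives $\dim(\mathcal C_N+\mathcal W_N)\le\varphi(N)/2+8$.

Now take $d=N/p\ge\sqrt N$. Lemmas 3.1 and 3.2, with $e'=1$ and $e\in\{2,3\}$ prime to $p$, give

$$\dim(\mathcal C_d+\mathcal W_d)/\mathcal C_d\le\varphi(d)/2+8-c\,d^{1/4} \tag{9}$$

for some $c=c(\ell)>0$. Each remaining $\mathcal W_{d'}$ has dimension at most $\varphi(d')/2$. Adding these bounds gives (7).

**Case $N=2p$.** Apart from the class of 2, every $\mathcal C_d$ lies in $\mathcal C_p$. Both $w_p$ and $w_{2p}$ belong to $E_p$. They are prime to 2, by (8) and the congruence $\theta_{-\zeta}\equiv\theta_\zeta\pmod 2$. Lemma 3.1 bounds $\dim(\mathcal C_p+\mathcal W_{2p})$ by $\varphi(p)/2+8$, and (9) holds with $d=p$. This gives (7).

**Case $N=pq$ with $q$ odd.** Again $\dim(\mathcal C_N+\mathcal W_N)\le\varphi(N)/2+8$.

By the box principle there are positive $e,e'<\sqrt p$ with $e\equiv\pm qe'\pmod p$. They are distinct, because $q\not\equiv\pm1\pmod p$. For $\eta$ of order $p$,

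$$\frac{1-\eta^q}{1-\eta}=\prod_{\omega^q=1,\ \omega\ne1}(1-\omega\eta).$$

So the units of Lemma 3.2 lie in $\mathcal C_N$. By (8), $w_p$ is prime to $q$. Hence $\mathcal C_p+\mathcal W_p$ contributes at most $\varphi(p)/2+8-c\,p^{1/4}$ further dimensions.

It remains to show that $\mathcal C_q+\mathcal W_q$ contributes at most $\varphi(q)/2+O(1)$. This is clear if $q\le|k|+1$. Otherwise Lemma 3.1 applies to $w_q$, unless some prime $\mathfrak p\mid p$ of $E_q$ divides $w_q$.

Suppose there is such a $\mathfrak p$. It is unique, because the conjugates of $w_q$ are coprime away from $q$. Choose $\zeta_N=\zeta_q\zeta_p$. The extension $E_N/E_q$ is totally ramified above $p$, and by (6) the element $\theta_{\zeta_N}-\theta_{\zeta_q}$ is a uniformizer at every prime above $p$. So the norm of $w_N$ to $E_q$ has order 1 at $\mathfrak p$ and order 0 at the other primes above $p$. Dividing $w_q$ by a power of this norm gives an element to which Lemma 3.1 applies. This does not change $\mathcal W_q+\mathcal W_N$.

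Thus (7) holds in every case. Theorem 2.4 bounds $V_j^2$ and $|Q|^j$, and Theorem 2.1 follows. $\square$

### 3.3 Proof of Theorem 2.2

Let $n_0=p$ be a large prime and $n=pj$. Now $X=\alpha^j$ and $Z=\beta^j$ are coprime integers. Let the $a_i$ be the primitive $p$th roots of unity, so that $m=p-1$. Take $K$ and $S$ as before, with $N=p$. It suffices to prove that $m-t\gg\sqrt p$.

Put $L=L_p$, $\zeta=\zeta_p$, $G=\operatorname{Gal}(L/\mathbb Q)$ and $R=\mathbb F_\ell[G]$, and let $\iota$ be complex conjugation. Let $w$ be $X-\zeta Z$ divided by the highest power of $1-\zeta$ that divides it. The rational primes below the prime factors of $w$ are congruent to 1 modulo $p$, so they do not divide $k$. By (4), $(w)=\mathfrak a^\ell$ for an ideal $\mathfrak a$. We must bound the dimension of $\mathcal C_p+Rw$ in $\widetilde L$.

Let $\mathfrak J$ be the ideal of those $x\in R$ with $(1-\iota)xw=0$. Since $G$ is cyclic, $\mathfrak J$ has a generator $\vartheta$. Let $w'\in L^*$ represent $\vartheta w$.

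Modulo $\mathcal C_p$, the class of $w'$ comes from $E_p$. For odd $\ell$ this holds because $w'^2$ has the same class as $w'\overline{w'}$. For $\ell=2$ we have $w'/\overline{w'}=\pm y^2$. Multiplying $w'$ by $\zeta-\zeta^{-1}$ if necessary, we may take the plus sign. Then $y\bar y=1$, so $y=y_1/\bar y_1$ for some $y_1$, and $w'/y_1^2$ is real. Lemma 3.1 now gives

$$t\le\frac{p-1}2+9+\dim R/\mathfrak J. \tag{10}$$

Put $\Theta=\sum_{0<i<p/2}\sigma_i^{-1}$. By Stickelberger's factorization of Jacobi sums [25, Ch. 6], $\mathfrak a^\Theta=(\gamma)$ with $\gamma\bar\gamma=\mathrm N\mathfrak a$. The unit $w^\Theta/\gamma^\ell$ has all its absolute values equal to 1, so it is a root of unity. Thus $\Theta w=0$ in $\widetilde L$.

The elements $(\sigma_b-1)\Theta$ therefore kill $w$, and they lie in $(1-\iota)\mathbb Z[G]$. For $2\le b\le\sqrt p/2$, the least $i\ge1$ for which $\sigma_i^{-1}$ occurs in $(\sigma_b-1)\Theta$ is $\lceil p/(2b)\rceil$, and its coefficient is $-1$. These values of $i$ are distinct, so the elements are independent modulo $\ell$. Hence

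$$\dim R/\mathfrak J=\dim\,(1-\iota)Rw\le\frac{p-1}{2}-\frac{\sqrt p}2+2.$$

With (10), this gives $t\le m-\sqrt p/2+11$, and Theorem 2.4 applies. $\square$

## 4 Two examples

When the class group is known, the trivial bound $t\le s$ may already suffice. Take the $a_i$ as in Section 3.2.

**Squares at multiples of 26.** Let $N=26$, $\ell=2$ and $K=E_{13}$, which has class number 1. There are six real places, one prime above 2 and one above 13. So $s=8$ and $m=12$, and (3) follows from $8+8/9<9$. Hence $U_n(P,Q)=ky^2$ with $26\mid n$ is effectively solvable for every $k\mid26$.

**Cubes at multiples of 81.** Let $N=81$, $\ell=3$ and $K=L_{81}$, whose class number is prime to 3. Here $s=28$ and $m=40$, and (3) follows from $28+28/37<37$. Hence $U_n(P,Q)=ky^3$ with $81\mid n$ is effectively solvable for every $k\mid9$.

## 5 Proof of Theorem 2.4: the tower

Let $z$ be a coordinate on $\mathbb P^1$. Put $b_i=1/a_i$ and $\xi=Z/X$. For a pro-$\ell$ group, write $\Phi^L$ for the $L$th iterated Frattini subgroup.

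**Proposition 5.1.** *Under the hypotheses of Theorem 2.4, there is an extension $F/K$ of effectively bounded degree with the following property. For every $L\ge1$ there is a geometrically connected Galois cover $Y\to\mathbb P^1_F$ such that:*

1. *its group is an $\ell$-group of order at least $2^{2^L}$, with $\Phi^L=1$;*
2. *it is ramified only above the $b_i$, with indices dividing $\ell$;*
3. *every point above $0$ and every point above $\xi$ is $F$-rational.*

### 5.1 The Galois action

Let $\Omega$ be the maximal pro-$\ell$ extension of $\overline K(z)$ with ramification as in condition 2. It is Galois over $K(z)$. By Riemann's existence theorem, $\Pi=\operatorname{Gal}(\Omega/\overline K(z))$ has the pro-$\ell$ presentation

$$\Pi=\langle x_1,\dots,x_m\mid x_1^\ell=\dots=x_m^\ell=x_1\cdots x_m=1\rangle,$$

where $x_i$ generates the inertia group of a place $\tilde b_i$ above $b_i$.

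Choose places of $\Omega$ above $0$ and $\xi$. Their decomposition groups give sections $s_0,s_1$ of the map $\operatorname{Gal}(\Omega/K(z))\to G_K=\operatorname{Gal}(\overline K/K)$. For $\sigma\in G_K$ and $g\in\Pi$, put

$${}^\sigma g=s_0(\sigma)\,g\,s_0(\sigma)^{-1},\qquad c(\sigma)=s_1(\sigma)s_0(\sigma)^{-1},\qquad \sigma*g=c(\sigma)\,{}^\sigma g.$$

Then $*$ is an action of $G_K$ on the set $\Pi$. We extend it linearly to $\mathbb F_\ell[[\Pi]]$, whose augmentation ideal we denote by $I$.

This action is unramified at every $v\notin S$, by the argument of [12, §3]. The points $0,b_1,\dots,b_m$ are distinct modulo $v$. By Grothendieck's specialization theorem [15, Exp. XIII], each finite subcover extends to a tame cover over the strict henselization at $v$, and the fibre over $0$ splits. By Abhyankar's lemma, near $b_i$ the cover is étale or is given by an $\ell$th root of a local equation of $b_i$. The intersection multiplicity $\operatorname{ord}_v(X-a_iZ)$ is divisible by $\ell$, so the fibre over $\xi$ splits too.

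Let $W\subseteq K(S,\ell)$ be the $t$-dimensional space of Theorem 2.4. We claim that, for $y\in I^j$ with $j\ge0$,

$$\sigma*y-y\in I^{j+1},\qquad\text{and}\qquad \sigma*y-y\in I^{j+2}\ \text{ if $\sigma$ fixes } K(W^{1/\ell}). \tag{11}$$

Since $K$ contains the $\ell$th roots of unity, ${}^\sigma x_i=g_ix_ig_i^{-1}$, where $g_i\in\Pi$ is any element with $g_i\tilde b_i=s_0(\sigma)\tilde b_i$. So ${}^\sigma x_i-x_i\in I^2$. Together with $c(\sigma)-1\in I$, this proves the first assertion.

For the second, the fixed field of $\Phi(\Pi)$ is generated by the functions

$$y_j=\left(\frac{1-a_jz}{1-a_1z}\right)^{1/\ell}.$$

Their values above $0$ and above $\xi$ lie in $K(W^{1/\ell})$. Hence $c(\sigma)\in\Phi(\Pi)\subseteq1+I^2$.

A point of this abelian cover above $b_i$ is determined by the values of the ratios $y_j/y_{j'}$ with $j,j'\ne i$. These values are $\ell$th roots of $(a_i-a_j)/(a_i-a_{j'})$. So $s_0(\sigma)$ fixes every such point, and we may take $g_i\in\Phi(\Pi)$. Then ${}^\sigma x_i-x_i\in I^3$, which proves (11).

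### 5.2 A large quotient with trivial action

By (11), the action factors through the Galois group of the maximal pro-$\ell$ extension of $K$ unramified outside $S$. By Kummer theory, the Frattini quotient of this group is dual to $K(S,\ell)$. So it has generators $\sigma_1,\dots,\sigma_s$, of which the last $s-t$ fix $K(W^{1/\ell})$.

Let $\mathcal F$ be the free pro-$\ell$ group on these letters. Its completed group algebra is the ring of non-commutative power series in the $\sigma_i-1$. Give $\sigma_i-1$ degree 1 for $i\le t$ and degree 2 for $i>t$. Let $\mathcal F_j$ be the open normal subgroup of those $\sigma$ for which $\sigma-1$ has no terms of degree less than $j$. The group $\mathcal F_j/\mathcal F_{j+1}$ is elementary abelian. Its dimension is at most $e_j$, the number of monomials of degree $j$.

Put $\tau=1/(m-3)$. Condition (3) says that $t\tau+s\tau^2<1$. Hence

$$\sum_je_j\tau^j=\bigl(1-t\tau-(s-t)\tau^2\bigr)^{-1}<\infty.$$

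On the other hand, $1-(m-1)\tau+m\tau^2=(6-m)\tau^2<0$. We can therefore compute $J\ge2$ such that

$$1-(m-1)\tau+m\tau^2+(m+1)\sum_{j\ge J}e_j\tau^j<0. \tag{12}$$

Let $F$ be the fixed field of the image of $\mathcal F_J$. Its degree over $K$ is at most $\ell^{e_1+\dots+e_{J-1}}$.

For each $j\ge J$, lift a basis of $\mathcal F_j/\mathcal F_{j+1}$ to $\mathcal F_j$. These lifts topologically generate $\mathcal F_J$. For a lift $\sigma\in\mathcal F_j$, (11) shows that $\sigma*y\equiv y\pmod{I^j}$ for all $y$. So the $m+1$ elements

$$c(\sigma),\qquad {}^\sigma x_i\,x_i^{-1}\quad(1\le i\le m)$$

lie in $1+I^j$, that is, in the $j$th Zassenhaus subgroup of $\Pi$.

Let $\pi:\Pi\to\Gamma$ be the quotient by all these elements. Then $\Gamma$ has a presentation with $m-1$ generators and $m$ relations of degree at least 2. For each $j\ge J$, it has at most $(m+1)e_j$ further relations of degree at least $j$.

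We use the Golod–Shafarevich–Vinberg theorem [13, §§2–3]. It says that if a pro-$\ell$ group has $g$ generators and relations of Zassenhaus degrees $d_1,d_2,\dots$, and if $1-g\tau+\sum\tau^{d_i}<0$ with $0<\tau<1$, then $\sum\beta_j\tau^j$ diverges. Here $\beta_j$ is the dimension of the $j$th graded piece of the completed group algebra for the augmentation filtration.

By (12), this applies to $\Gamma$. Since $\beta_{i+j}\le\beta_i\beta_j$, divergence forces $\beta_j\ge\tau^{-j}\ge4^j$ for every $j$. The group $\Phi^L(\Gamma)$ lies in the $2^L$th Zassenhaus subgroup, so

$$|\Gamma/\Phi^L(\Gamma)|\ge\beta_{2^L-1}\ge2^{2^L}.$$

The $\sigma$ satisfying $\pi(\sigma*g)=\pi(g)$ for all $g$ form a closed subgroup. It contains the chosen lifts, so the identity holds for every $\sigma\in G_F$. Thus $g\,s_0(\sigma)\mapsto\pi(g)$ is a homomorphism $\operatorname{Gal}(\Omega/F(z))\to\Gamma$. It is surjective on $\Pi$ and trivial on both $s_0(G_F)$ and $s_1(G_F)$. Its reduction modulo $\Phi^L(\Gamma)$ defines the required cover. This proves Proposition 5.1. $\square$

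## 6 Proof of Theorem 2.4: the height bound

**Proposition 6.1.** *If covers as in Proposition 5.1 exist, then $h=\log\max(|X|,|Z|)$ is bounded effectively in terms of $\ell$, the $a_i$ and $[F:\mathbb Q]$.*

Unless otherwise marked, implied constants depend effectively on these data only. We assume that $h$ is large in terms of them.

Choose the least $L$ with $2^{2^L}\ge h^8$, so that $L\ll\log\log h$. Let $Y$ be the corresponding cover, of degree $\Delta\ge h^8$. For each place $v$ of $F$, let $|\cdot|_v$ extend the usual absolute value on $\mathbb Q$, and put $d_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$.

### 6.1 Discs over which the cover splits

Put $\epsilon_v=1/2$ for infinite $v$ and $\epsilon_v=|\ell|_v^{2L}$ for finite $v$. For $\eta\in\{0,\xi\}$, let $\mathcal D_v(\eta)\subset\mathbb C_v$ be the open disc with centre $\eta$ and radius

$$\rho_v(\eta)=\epsilon_v\min(1,|\eta-b_1|_v,\dots,|\eta-b_m|_v).$$

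Through each point of $Y$ above $\eta$ there is a unique analytic section over $\mathcal D_v(\eta)$. For infinite $v$ this is the monodromy theorem.

For finite $v$, write the cover as a succession of $L$ elementary abelian covers. Each is obtained by adjoining $\ell$th roots of functions $g$ on the preceding one. Suppose the preceding one has a section over an open disc of radius $\rho$ about $\eta$ that contains no $b_i$. Along this section, $g$ has finitely many zeros and poles, each of order divisible by $\ell$. So $g=g_0^\ell g_1$, where $g_0\in\mathbb C_v(z)$ and $g_1$ is an invertible analytic function with $g_1(\eta)=1$.

Such a function satisfies $|g_1(z)-1|_v\le|z-\eta|_v/\rho$. Hence the binomial series for $g_1^{1/\ell}$ converges on the open disc of radius $|\ell|_v^2\rho$. After $L$ steps we obtain the required section.

Since $\sum_v d_v\log^+|\eta-b_i|_v^{-1}=h(\eta-b_i)$, we have

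$$\sum_vd_v\log\frac1{\rho_v(\xi)}\le A:=(m+1)h,\qquad \sum_vd_v\log\frac1{\rho_v(0)}\le B, \tag{13}$$

with $1\le B\ll\log\log h$.

### 6.2 The places at which $\xi$ is close to $0$

Put

$$\mu_v=d_v\log^+\frac{\min(\rho_v(0),\rho_v(\xi))}{|\xi|_v},\qquad M_p=\sum_{v\mid p}\mu_v\quad(p\le\infty).$$

The $a_i$ are integers, so $|b_i|_v\ge1$ at every finite place. It follows that $M_p=\operatorname{ord}_p(Z)\log p$ for $p\ne\ell,\infty$. For $p=\ell$ and $p=\infty$,

$$0\le\log^+|1/\xi|_p-M_p\ll L.$$

Therefore $h-O(L)\le\sum_pM_p\le h$.

If $0<M_p\le\frac12\log h$, then $p\le\sqrt h$ or $p\in\{\ell,\infty\}$. Such $p$ contribute only $O(\sqrt h\log h)$ to this sum. Hence $\sum_p M_p^2\ge\frac14h\log h$, and

$$\sum_v\mu_v^2\ge\frac{h\log h}{4[F:\mathbb Q]}. \tag{14}$$

The proof turns on the fact that this exceeds $AB\ll h\log\log h$.

Fix a point $R_0$ above $\xi$. If $\mu_v>0$, each of the two discs contains the centre of the other. The section through $R_0$ then meets the fibre over $0$ in a point $R(v)$, which is $F$-rational. By uniqueness, the section through $R(v)$ passes through $R_0$.

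Give each point $R$ above $0$ the mass $\sum_{R(v)=R}\mu_v$. Let $R_1,\dots,R_q$ be the points of mass at least 1, and let $m_1,\dots,m_q$ be their masses. The total mass is at most $h$, so the discarded points contribute at most $h$ to the sum of the squared masses. By (14),

$$\sum m_i\le h,\qquad\sum m_i^2\gg h\log h.$$

Define $\lambda_0=h^2$, and $\lambda_i=h^2m_i/(2B)$ for $1\le i\le q$. For large $h$ we then have $\sum_{i\ge0}\lambda_i\le h^3$ and

$$\sum_{i\ge1}\lambda_im_i-\lambda_0A\ge\frac{h^2}2,\qquad \lambda_0m_i-\lambda_iB\ge\frac{h^2}2\quad(1\le i\le q). \tag{15}$$

### 6.3 An auxiliary function

Choose a generator $f$ of $F(Y)/F(z)$ that is integral over $\mathcal O_F[z]$. Put $H_v=\max(1,|\xi|_v)$ for finite $v$, and twice this for infinite $v$. Then $|z|_v\le H_v$ on both discs, and $\sum d_v\log H_v=h+\log2$. Along all our sections, $|f|_v$ is bounded by a constant, which can be taken to be 1 for almost all $v$.

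Let $\nu$ be an integer tending to infinity, with $\xi$, $Y$ and $f$ fixed. We seek a function

$$\Psi=\sum_{0\le a<\nu}\ \sum_{0\le b<\Delta}c_{ab}z^af^b,\qquad c_{ab}\in F,$$

with $\operatorname{ord}_{R_i}\Psi\ge\lambda_i\nu$ for $0\le i\le q$. This imposes $E\le2h^3\nu$ linear conditions over $F$ on $\Delta\nu$ unknowns. Each condition is the vanishing of a Taylor coefficient of order at most $h^3\nu$, in the variable $z$ or $z-\xi$.

By Cauchy's inequality and (13), the vector of coefficients of each condition has logarithmic height at most

$$\mathcal H=h^3\nu A+\nu(h+\log2)+O_{Y,f,\xi}(1).$$

For large $\nu$ this is $O(h^4\nu)$. Siegel's lemma [2, §2.9] gives a non-zero solution $(c_{ab})$ of projective height at most

$$\frac{E}{\Delta\nu-E}\bigl(\mathcal H+\log(\Delta\nu)\bigr)+O_F(1).$$

Since $\Delta\ge h^8$, this is at most $\nu$ for large $\nu$. The functions $z^af^b$ are linearly independent, so $\Psi\ne0$.

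Let $\kappa\ge\nu$ be the least of the ratios $\operatorname{ord}_{R_i}\Psi/\lambda_i$, and fix an index $i$ at which it is attained. Let $\eta$ be the point below $R_i$, and let $\gamma\in F^*$ be the leading Taylor coefficient of $\Psi$ at $R_i$. Write $\|\Psi\|_v$ for the supremum of $|\Psi|_v$ along the section through $R_i$. Then

$$\sum_vd_v\log\|\Psi\|_v\le\nu(h+2)$$

for large $\nu$. At every place, Cauchy's inequality gives

$$|\gamma|_v\le\|\Psi\|_v\,\rho_v(\eta)^{-\kappa\lambda_i}.$$

Suppose that, at $v$, the section through $R_i$ also passes through a point $R_j$ of the other fibre. There $\Psi$ vanishes to order at least $\kappa\lambda_j$. By Schwarz's lemma, the bound for $|\gamma|_v$ improves by the factor $(|\xi|_v/\rho_v(\eta))^{\kappa\lambda_j}$.

Now apply the product formula to $\gamma$. It gives

$$0\le\nu(h+2)+\kappa\Bigl(\lambda_0A-\sum_{j\ge1}\lambda_jm_j\Bigr)\qquad\text{if } i=0,$$

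$$0\le\nu(h+2)+\kappa(\lambda_iB-\lambda_0m_i)\qquad\text{if } i\ge1.$$

In both cases, (15) and $\kappa\ge\nu$ imply $h^2/2\le h+2$. This is false for large $h$. Proposition 6.1 follows, and with it Theorem 2.4. $\square$
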